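\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{Cutoff for $k$-wise independence in local random reversible circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random reversible circuit is a product of independent uniform permutations of three bits. We ask at which depth the brickwork circuit on a $D$-dimensional box of side $L$ becomes almost $k$-wise independent. We show that depth $O(L)+\tilde O(k)$ is enough, which matches the lower bound $\Omega(L+k)$ up to logarithms in the second term. Earlier bounds for local circuits were products of a power of $L$ and a power of $k$. We locate the mixing time from every $k$-tuple of inputs and deduce cutoff in every dimension when $k=o(L/\log^4L)$. On a line of $n$ wires the cutoff occurs after $7n/9$ rounds. The proof follows the fronts of the set of wires on which two strings differ, and shows that entropy decays quickly behind them.
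\end{abstract}

\section{Introduction}

A reversible circuit on $n$ wires is a product of gates, each of which permutes the eight possible values of three wires. Gowers \cite{G96} proved that a product of polynomially many random gates is almost $k$-wise independent: the images of any $k$ distinct inputs are close in law to their images under a uniform permutation of $\{0,1\}^n$. These circuits are a basic model of a block cipher. When the wires sit in a $D$-dimensional box of side $L$ and the gates act on neighbours, there are two evident obstructions to small depth. Information must cross the box, which takes depth of order $L$. The circuit must also contain about $nk$ random bits, which takes depth of order $k$. The problem is to decide whether there is any other obstruction.

For gates on arbitrary triples, the bound of Gowers was improved in \cite{HMMR,BH08}, and Gretta, He and Pelecanos \cite{GHP} reached $\tilde O(nk)$ gates. For local gates, the bounds known to us are products rather than sums. He and O'Donnell \cite{HO} obtained depth $n\,\tilde O(k^2)$ for a one-dimensional brickwork. Gay, He, Kocurek and O'Donnell \cite{GHKO} obtained $\sqrt n\,\tilde O(k^3)$ in two dimensions, for circuits that alternate long phases along rows and columns. Chen et al.\ \cite{CHH} proved spectral gap estimates with no polynomial loss in $k$. However, the usual passage from the gap to the mixing time costs a factor $nk$, so even a constant gap would only give depth $O(nk)$. We show that depth $O(L)+\tilde O(k)$ suffices.

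A family of chains has a cutoff when its distance to equilibrium falls from near $1$ to near $0$ in a time negligible with respect to the mixing time \cite{AD86}. Feng and Ippoliti \cite{FI} conjectured this behaviour for closely related local reversible circuits, and we prove it for uniform gates. Our guide is Ertul's proof of cutoff for the Fredrickson--Andersen one spin facilitated model (FA-1f) at high vacancy density \cite{E22}, which builds on \cite{BCMRT,BDT,GLM}. There, fronts erode the largest interval without an empty site, a ``Zeros Lemma'' provides many empty sites behind them, and a configuration with many empty sites relaxes quickly. The two problems are related. Suppose that a gate adds to one bit a uniform Boolean function of its two neighbours. The wires on which two strings differ then follow the update rule of the empty sites of FA-1f with $q=1/2$.

We apply this scheme to all pairs among the $k$ strings at once. Fronts erode the largest region in which two strings agree. Behind the fronts, any logarithmic number of wires tells all $k$ strings apart, and those wires can serve as an address to modify one string without touching the others. The resulting entropy decay takes place in all parts of the box in parallel, which is why $L$ and $k$ add up.

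Several tools come from elsewhere. The use of a logarithmic Sobolev inequality on well-prepared configurations is from \cite{BCMRT} and, for circuits, \cite{GHP}; see also \cite{PS} for linear gates. Addressing one string goes back to \cite{BH08}, and our addressing circuit is the Toffoli ladder of \cite{Bar}. The biased front and the dual process are classical counterparts of those used for quantum circuits in \cite{NVH,KRPS,DHB}. The coupled region of Lemma \ref{lem:couple} is an idea from the contact process \cite{DG}. The martingale approach to passage times is due to Kesten \cite{K93}, and Lin and Smith \cite{LS} used it to prove cutoff for the North-East model.

Section \ref{sec:def} contains the model and the results. Section \ref{sec:pair} studies one pair of strings, and Section \ref{sec:relax} proves the relaxation estimate. Section \ref{sec:front} shows that the front is concentrated. The proofs are completed in Section \ref{sec:cut}.

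\section{Definitions and main result}\label{sec:def}

\subsection{Brickwork circuits}

Fix $D\ge1$. For $m\ge2$, let $L=3m$, $V=\{1,\dots,L\}^D$ and $n=L^D$. The elements of $V$ are the \emph{wires}. For $1\le i\le D$ we define two layers of disjoint triples, by fixing all coordinates but the $i$-th:
\begin{itemize}
\item in $\cA_i$, the $i$-th coordinate runs over $\{3j-2,3j-1,3j\}$, for some $1\le j\le m$;
\item in $\cB_i$, it runs over $\{3j-1,3j,3j+1\}$, for some $1\le j\le m-1$.
\end{itemize}
A \emph{round} applies $\cA_1,\cB_1,\dots,\cA_D,\cB_D$ in this order, with an independent uniform permutation of $\{0,1\}^3$ on each triple. Time is counted in rounds, so time $t$ means depth $2Dt$.

Let $k\ge2$, and let $\Omega_k$ be the set of tuples $x=(x^1,\dots,x^k)$ of distinct strings in $\{0,1\}^V$. Applying the same circuit to the $k$ strings defines a Markov chain $(X_t)$ on $\Omega_k$. It preserves the uniform law $\pi$. We set
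\[
d_x(t)=\|\P_x(X_t\in\cdot)-\pi\|_{TV},\qquad t_x(\e)=\min\{t:d_x(t)\le\e\},\qquad \tmix(\e)=\max_x t_x(\e).
\]
Thus the circuit is $\e$-approximately $k$-wise independent exactly when $t\ge\tmix(\e)$.

We call $\{3j-2,3j-1,3j\}$ the $j$-th \emph{cell}, and measure all distances in cells:
\[
\rho(y,z)=\max_{1\le i\le D}\big|\lceil y_i/3\rceil-\lceil z_i/3\rceil\big| .
\]
Write $\Delta(x^i,x^j)$ for the set of wires on which $x^i$ and $x^j$ differ. The size of the largest region of agreement is measured by
\[
R(x)=1+\max_{i<j}\ \max_{z\in V}\ \rho\big(z,\Delta(x^i,x^j)\big)\in\{1,\dots,m\}.
\]
Let $a_0=\lceil\log_2(40D)\rceil$. For a pair $i<j$ and a wire $z$, consider the first time at which $\rho(z,\Delta(X^i_t,X^j_t))\le a_0$. We let $T(x)$ be the largest expectation of this time, over all pairs and all $z$.

Throughout, $\e\in(0,1/2)$ and
\[
\Lambda=\log(nk/\e),
\]
so that $\Lambda>3$. The letters $c,C$ denote positive constants that depend only on $D$ and may change at each occurrence.

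\subsection{Main result}

\begin{thm}\label{thm:main}
Assume that $L\ge40\Lambda$. Let $x\in\Omega_k$ and $R=R(x)$. Then
\begin{equation}\label{eq:m1}
c\,(R+k)\le t_x(\e)\le C\big(R+k\Lambda^4+\Lambda^{D+1}\big).
\end{equation}
Moreover, for $t=t_x(\e)$ and for $t=t_x(1-\e)$,
\begin{equation}\label{eq:m2}
|t-T(x)|\le C\big(\Lambda^{D+2}\sqrt R+k\Lambda^4\big).
\end{equation}
If $D=1$, the same two times satisfy
\begin{equation}\label{eq:m3}
\Big|t-\frac{7R}{3}\Big|\le C\Big(\sqrt{R\log\frac{nk}{R\e}}+k\Lambda^4\Big).
\end{equation}
\end{thm}

The time $T(x)$ only involves pairs of strings. So when $k$ is small compared with $R$, all $k$ strings mix as soon as the slowest pair does. In \eqref{eq:m3}, the constant $3/7$ is the speed of the front in cells per round. The assumption allows $k$ and $1/\e$ to be exponentially large in $L$. Taking the worst tuple gives the following result.

\begin{thm}\label{thm:cutoff}
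Assume that $L\ge40\Lambda$. Then
\[
c\,(L+k)\le\tmix(\e)\le C\big(L+k\Lambda^4+\Lambda^{D+1}\big).
\]
There is a number $T_L\in[L/3-C,\,CL]$, independent of $k$ and $\e$, such that $\tmix(\e)$ and $\tmix(1-\e)$ are both
\[
T_L+O\big(\Lambda^{D+2}\sqrt L+k\Lambda^4\big).
\]
If $D=1$, both are
\[
\frac{7n}{9}+O\big(\sqrt{n\log(k/\e)}+k\Lambda^4\big).
\]
In particular, the chain has a cutoff in every dimension when $k=o(L/\log^4L)$.
\end{thm}

For $k\ge L$ the circuit uses $\tilde O(nk)$ gates, as many as without any geometric constraint. We do not remove the factor $\Lambda^4$, and we do not prove that $T_L/L$ converges when $D\ge2$. The smaller gate set of \cite{FI} is not covered. Neither are errors as small as $2^{-nk}$, which the spectral bounds quoted above do reach.

\section{Coupling with an additive process and consequences}\label{sec:pair}

\subsection{Graphical construction}

A uniform gate sends two distinct values to a uniform pair of distinct values. The set on which the outputs differ is therefore uniform among the seven non-empty subsets of the triple.

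Accordingly, attach to every gate $g$ of the circuit an independent uniform non-empty subset $P_g$ of its triple, which we also call $g$. For a non-empty $S\subset V$, the process $\Delta^S$ starts from $S$. When $g$ acts, the trace of the current set on $g$ is replaced by $P_g$ if it is non-empty, and stays empty otherwise. For $S=\Delta(x^i,x^j)$, this process has the law of $\Delta(X^i_t,X^j_t)$, also between the layers of a round.

The set $\Delta_t^S$ is never empty, and $\Delta_t^{S\cup S'}=\Delta_t^S\cup\Delta_t^{S'}$. In particular it increases with $S$. Let $S^+=\{y:\rho(y,S)\le1\}$. In a round, each coordinate of a path through the gates changes by at most one cell, so
\begin{equation}\label{eq:speed}
\Delta_{t+1}^S\subset(\Delta_t^S)^+\qquad\text{and}\qquad\Delta_t^S\subset(\Delta^S_{t+1})^+ .
\end{equation}

The \emph{dual process} $Z$ reads the gates backwards. At $g$, the trace of $Z$ on $g$ becomes all of $g$ if $Z$ meets $P_g$, and becomes empty otherwise. Start it from a set $A$ at time $t$, and let $Z_u$ be its state after $u$ backward rounds. Checking one gate at a time gives
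\begin{equation}\label{eq:dual}
\Delta_t^S\cap A\ne\emptyset\iff\Delta_{t-u}^S\cap Z_u\ne\emptyset .
\end{equation}
The set $Z_u$ lies within distance $u$ of $A$. It depends only on the gates of the last $u$ rounds that lie within distance $u+1$ of $A$.

\begin{lem}\label{lem:dual}
The quantity $2^{-|Z|}$ is a martingale, layer by layer. In particular $\P(Z_u=\emptyset)\le2^{-|A|}$. Moreover, there is an absolute constant $\kappa<1$ such that, for all $u$ and $N$,
\[
\P\big(Z_u\notin\{\emptyset,V\},\ |Z_u|\le N\big)\le2^{N/2}\kappa^u .
\]
\end{lem}

\begin{proof}
If $|Z\cap g|=j$, the new trace is empty with probability $p_j=(2^{3-j}-1)/7$ and full otherwise. Since $p_j+(1-p_j)/8=2^{-j}$, the first claim follows.

By Jensen's inequality, $2^{-|Z|/2}$ is a supermartingale. A gate with $j\in\{1,2\}$ multiplies its expectation by at most some $\kappa<1$, and the other gates do not change $Z$. The triples of one round connect $V$. So a round started from $Z\notin\{\emptyset,V\}$ contains a first layer with such a gate, and this layer is determined by $Z$. Since $\emptyset$ and $V$ are absorbing, we get $\E[2^{-|Z_u|/2};\,Z_u\notin\{\emptyset,V\}]\le\kappa^u$. Markov's inequality concludes.
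\end{proof}

\subsection{The front}\label{sec:tag}

Fix a wire $z$. We follow one element of $\Delta^S_t$, called the \emph{tag}, which starts from a point of $S$ closest to $z$. When a gate $g$ acts on the tag, the tag moves to an extreme element of $P_g$. In the two layers of direction $i$, it takes the leftmost element if its $i$-th cell was to the right of that of $z$ at the start of the round. Otherwise it takes the rightmost element.

Suppose that the tag is in cell $j$ and follows the rightmost rule. It reaches cell $j+1$ if the first subset meets $\{3j-1,3j\}$ and the second contains $3j+1$. This has probability $\frac67\cdot\frac47$. It falls back to cell $j-1$ if the first subset is $\{3j-2\}$ and the second avoids $3j-2$. This has probability $\frac17\cdot\frac37$. For the leftmost rule, the corresponding probabilities are $\frac47\cdot\frac67$ and $\frac37\cdot\frac17$. In both cases the tag advances by $\eta$ cells in the chosen direction, where
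\begin{equation}\label{eq:eta}
\P(\eta=1)=\tfrac{24}{49},\qquad\P(\eta=0)=\tfrac{22}{49},\qquad\P(\eta=-1)=\tfrac3{49},
\end{equation}
except that steps out of the box are suppressed.

Let $\tau_z=\min\{t\ge0:\rho(z,\Delta_t^S)\le a_0\}$ and $h_z(S)=\E\tau_z$.

\begin{lem}\label{lem:tag}
Let $d=\rho(z,S)$. There is $c_0=c_0(D)>0$ such that:
\begin{enumerate}
\item $\P(\rho(z,\Delta_t^S)>a)\le12D\,2^{-a}$ for all $a\ge0$ and $t\ge4d$;
\item $\P(z\in\Delta_t^S)\ge c_0$ for all $t\ge4d+a_0+1$;
\item $\P(\tau_z>t)\le D\,2^d(7/8)^t$ for all $t\ge0$, and so $h_z(S)\le C(d+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_i(t)$ be the distance in cells between the tag and $z$ in coordinate $i$, and put $W_t=\sum_i2^{\rho_i(t)}$. We have $\E2^{-\eta}=40/49$, and $\rho_i(t+1)\le1$ when $\rho_i(t)=0$. Hence, conditionally on the first $t$ rounds,
\begin{equation}\label{eq:drift}
\E[W_{t+1}\mid\mathcal F_t]\le\tfrac{40}{49}W_t+2D .
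\end{equation}
Thus $\E W_t\le(40/49)^tD2^d+11D$. This is at most $12D$ for $t\ge4d$, which gives the first item.

At time $t-a_0-1$, the first item gives a point within distance $a_0$ of $z$ with probability at least $1/2$. From that point, some path through the gates ends at $z$ after exactly $a_0+1$ rounds. Each $P_g$ contains a given wire of $g$ with probability $4/7$. So the second item holds with $c_0=\frac12(4/7)^{2D(a_0+1)}$.

Before $\tau_z$ we have $W_t\ge40D$, and the right-hand side of \eqref{eq:drift} is then at most $\frac78W_t$. Hence $\E[W_t;\tau_z>t]\le(7/8)^tW_0$, which gives the third item.
\end{proof}

\subsection{Disagreement Lemmas}

The next two lemmas play the role of the Zeros Lemmas of \cite{BDT,E22}. The first says that, behind the front, the process no longer depends on its initial state.

\begin{lem}\label{lem:couple}
For every $\lambda\ge1$ there is an integer $s=s(\lambda)\le C\lambda^{D+1}$ with the following property. Let $t\ge4\rho(z,S)+6s$, and let $\Gamma$ be the process started from $V$ at time $t-s$, built with the same sets $P_g$. Then
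\[
\P\big(z\in\Gamma_t\setminus\Delta_t^S\big)\le e^{-\lambda}.
\]
\end{lem}

\begin{proof}
Choose integers $M,a\le C\lambda$ such that $(1-c_0)^M$ and $12DM2^{-a}$ are at most $e^{-\lambda}/3$. Set $u=4a+a_0+1$ and $N=M(12u+15)^D$. Then choose $s$ with $u\le s\le C\lambda^{D+1}$ and $2^{N/2}\kappa^s\le e^{-\lambda}/3$.

Run the dual from $\{z\}$ at time $t$. By \eqref{eq:dual}, we must bound the probability that $Z_s$ is non-empty and misses $\Delta^S_{t-s}$. This cannot happen if $Z_s=V$. By Lemma \ref{lem:dual}, at the price of $e^{-\lambda}/3$ we may assume that $|Z_s|>N$.

Condition on such a set $Z_s$. It is independent of the first $t-s$ rounds. A ball of radius $2u+2$ has at most $(12u+15)^D$ wires, so $Z_s$ contains points $y_1,\dots,y_M$ at mutual distances larger than $2u+2$. Put $t'=t-s-u$. Since $\rho(y_l,z)\le s$, we have $t'\ge4\rho(y_l,S)$. By Lemma \ref{lem:tag}(1), all the $y_l$ are within distance $a$ of $\Delta^S_{t'}$, except with probability $e^{-\lambda}/3$.

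Given such a set $\Delta^S_{t'}$, the events $\{y_l\in\Delta^S_{t'+u}\}$ depend on disjoint families of gates. Each has probability at least $c_0$, by Lemma \ref{lem:tag}(2). They all fail with probability at most $e^{-\lambda}/3$.
\end{proof}

\begin{lem}\label{lem:zeros}
Let $t\ge4\max_z\rho(z,S)+6s(\lambda)$. For every $A\subset V$,
\[
\P(\Delta_t^S\cap A=\emptyset)\le2^{-|A|}+ne^{-\lambda}.
\]
The same bound holds just after the layer $\cA_1$ of round $t+1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:couple}, $\Gamma_t\subset\Delta^S_t$ except with probability $ne^{-\lambda}$. The set $\Gamma_t$ misses $A$ exactly when the dual from $A$ is empty after $s$ rounds. This has probability at most $2^{-|A|}$.

For the second claim, let $Z$ be the dual of $A$ through the extra layer. Apply the first claim conditionally on $Z$, and use $\E2^{-|Z|}=2^{-|A|}$.
\end{proof}

\section{Relaxation results}\label{sec:relax}

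In this section, densities and $L^2$ norms refer to the uniform measure on all $k$-tuples of strings, distinct or not. For a density $f$ we write $\Ent f=\E[f\log f]$. We write $H(Y)$ for this quantity when $f$ is the density of $Y$. We use two classical inequalities.
\begin{itemize}
\item The logarithmic Sobolev inequality on the cube \cite{Gr}. If $f$ is a density on $\{0,1\}^N$ and $\theta_i$ flips the $i$-th bit, then
\begin{equation}\label{eq:lsi}
\Ent f\le\frac12\sum_{i=1}^N\big\|\sqrt f-\sqrt f\circ\theta_i\big\|^2 .
\end{equation}
\item For two densities $f$ and $f'$, one has $\|\sqrt f-\sqrt{f'}\|^2\le\E[f\log(f/f')]$.
\end{itemize}

Let $r$ be a positive multiple of $3$. A \emph{block} is a segment $I$ in direction $1$ which is a union of triples of $\cA_1$ and has between $4r$ and $8r$ wires. We identify its wires with their first coordinate. Every $b\in I$ has at least $2r$ wires of $I$ on one side. We define its \emph{address}
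\[
\Sigma_b=\{b+1,b+3,\dots,b+2r-1\}
\]
if that side is the right one, and take the mirror image otherwise. Let $G_b$ be the event that the $k$ strings have distinct restrictions to $\Sigma_b$.

Permutations of $\{0,1\}^I$ act on tuples string by string. Let $Q$ be the averaging operator over the group generated by all gates on the triples of $\cB_1$ contained in $I$.

\begin{lem}\label{lem:block}
Let $K=5000\,kr^3$. Let $f$ be a density on $(\{0,1\}^I)^k$ which is invariant under all gates on the triples of $\cA_1$ in $I$. Then
\[
\Ent(Qf)\le\Big(1-\frac1K\Big)\Ent f+\frac kK\sum_{b\in I}\E[f;G_b^c].
\]
\end{lem}

\begin{proof}
Put $\varphi=\sqrt f$ and $\delta=\Ent f-\Ent(Qf)$. For a bijection $\alpha$ of the set of tuples, let $\ell(\alpha)=\|\varphi-\varphi\circ\alpha\|$. Bijections preserve the uniform measure, so $\ell(\alpha\beta)\le\ell(\alpha)+\ell(\beta)$.

\emph{Three consecutive wires.} A gate $\gamma$ on a triple of $\cA_1$ has $\ell(\gamma)=0$. A gate $\gamma$ on a triple of $\cB_1$ leaves $Qf$ invariant. Since $\delta=\E[f\log(f/Qf)]$, we get
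\[
\ell(\gamma)\le2\big\|\varphi-\sqrt{Qf}\big\|\le2\sqrt\delta .
\]
The remaining triples of consecutive wires have the form $\{3j,3j+1,3j+2\}$. A gate on such a triple is conjugate to a gate of $\cB_1$ by the exchange of wires
\[
(3j-1\ \ 3j+2)=(3j+1\ \ 3j+2)\,(3j-1\ \ 3j+1)\,(3j+1\ \ 3j+2).
\]
This exchange is a product of two gates of $\cA_1$ and one gate of $\cB_1$. Hence every gate $\gamma$ on three consecutive wires of $I$ satisfies
\begin{equation}\label{eq:three}
\ell(\gamma)\le6\sqrt\delta .
\end{equation}

\emph{The ladder.} Fix $b\in I$, say with $\Sigma_b$ on its right. For $1\le i\le r$, put $a_i=b+2(r-i)$ and $b_i=a_i+1$. Thus $a_r=b$ and $\Sigma_b=\{b_1,\dots,b_r\}$. Given a pattern $w\in\{0,1\}^r$ and a string $y$, let $u_i=\mathbf 1\{y(b_i)=w_i\}$. Define the involutions
\[
F_1^w:\ y(a_1)\mapsto y(a_1)+u_1,\qquad F_i^w:\ y(a_i)\mapsto y(a_i)+u_i\,y(a_{i-1})\quad(2\le i\le r),
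\]
with addition modulo $2$. The map $F_i^w$ acts on at most three consecutive wires, does not change the address wires, and depends on $w$ only through $w_i$.

Once the address wires are fixed, $U_p=F_p^w\circ\dots\circ F_2^w$ is linear in the bits $y(a_i)$. Therefore $U_p\circ F^w_1\circ U_p^{-1}$ is a translation. It adds $u_1u_2\cdots u_i$ to $y(a_i)$ for every $i\le p$. Composing these translations for $p=r$ and $p=r-1$ adds $u_1\cdots u_r$ to $y(b)$ and changes nothing else. So a fixed word of length $4r-4$ in the $F_i^w$ flips $y(b)$ if the address of $y$ is $w$, and does nothing otherwise.

\emph{Flipping one bit of one string.} Fix $j\le k$. Let $T_i$ be the map on tuples which reads the address $w$ of the $j$-th string and applies $F_i^w$ to all $k$ strings. Addresses do not change, so $T_i$ is an involution. At every tuple it agrees with one of two fixed gates, according to the value of $w_i$. Hence \eqref{eq:three} gives $\ell(T_i)^2\le72\delta$.

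Let $\theta_{j,b}$ flip bit $b$ of string $j$. On $G_b$, the $j$-th string is the only one with address $w$. So the above word, written in the $T_i$, agrees with $\theta_{j,b}$ on $G_b$. It follows that
\[
\E\big[(\varphi-\varphi\circ\theta_{j,b})^2;G_b\big]\le(4r)^2\cdot72\,\delta=1152\,r^2\delta .
\]
Since $b\notin\Sigma_b$, the event $G_b$ is invariant under $\theta_{j,b}$. As $\varphi\ge0$, this gives
\[
\E\big[(\varphi-\varphi\circ\theta_{j,b})^2;G_b^c\big]\le2\,\E[f;G_b^c].
\]
There are at most $8rk$ pairs $(j,b)$. So \eqref{eq:lsi} yields $\Ent f\le K\delta+k\sum_b\E[f;G_b^c]$, which is the claim.
\end{proof}

We now use this lemma in all blocks at the same time.

\begin{prop}\label{prop:relax}
If $L\ge28\Lambda$, then $t_x(\e)\le C(R(x)+k\Lambda^4+\Lambda^{D+1})$ for every $x\in\Omega_k$.
\end{prop}

\begin{proof}
Take $r=3\lceil2\Lambda\rceil$, so that $6\Lambda\le r\le7\Lambda$ and $L\ge4r$. Partition $V$ into blocks $I_1,\dots,I_p$.

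Let $Y$ be the tuple just after the layer $\cA_1$ of round $t+1$. Let $Y'$ be obtained from $Y$ by applying those gates of $\cB_1$ that lie inside a block. The other gates of $\cB_1$ commute with these, and no gate increases $H$. Hence
\[
H(Y)\le H(X_t)\qquad\text{and}\qquad H(X_{t+1})\le H(Y').
\]

Write $Y_l$ for the restriction to $I_l$, and $Y_{<l}$ for the restriction to the earlier blocks. Let $H(\cdot\mid\cdot)$ denote the average of $H$ over the conditional laws. Given $Y_{<l}$, the variables $Y'_l$ and $Y'_{<l}$ are independent. The chain rule and the convexity of $H$ then give
\[
H(Y')=\sum_lH(Y'_l\mid Y'_{<l})\le\sum_lH(Y'_l\mid Y_{<l}).
\]
The conditional density $f$ of $Y_l$ given $Y_{<l}$ is invariant under the gates of $\cA_1$ in $I_l$. The conditional density of $Y'_l$ is $Qf$. We apply Lemma \ref{lem:block}, average, and sum over $l$. This gives
\begin{equation}\label{eq:rec}
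H(X_{t+1})\le\Big(1-\frac1K\Big)H(X_t)+\frac kK\sum_{b\in V}\P(Y\notin G_b).
\end{equation}

Let $t_0=4R(x)+6s(5\Lambda)$. For $t\ge t_0$, Lemma \ref{lem:zeros} and a union bound over pairs give
\[
\P(Y\notin G_b)\le\frac{k^2}2\big(2^{-r}+ne^{-5\Lambda}\big)\le k^2e^{-4\Lambda}.
\]
Also $H(X_{t_0})\le nk$. Iterating \eqref{eq:rec}, we get for $u\ge2K\Lambda$
\[
H(X_{t_0+u})\le nk\,e^{-u/K}+nk^3e^{-4\Lambda}\le2\e^2 .
\]
A law supported on $\Omega_k$ has smaller relative entropy with respect to $\pi$ than with respect to the uniform measure on all tuples. Pinsker's inequality therefore gives $d_x(t_0+u)\le\e$. Finally, $K\le Ck\Lambda^3$ and $t_0\le C(R(x)+\Lambda^{D+1})$.
\end{proof}

\section{Concentration of the front}\label{sec:front}

We use the maximal Azuma--Hoeffding inequality \cite{Ho}. If, given the past, each increment of a martingale $M$ lies in an interval of length $2b$, then
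\[
\P\big(\max_{u\le t}(M_u-M_0)\ge a\big)\le\exp\big(-a^2/(2tb^2)\big).
\]

\subsection{Hitting times in any dimension}

In this subsection we fix $z$ and write $h=h_z$ and $s=s(5\Lambda)$. The function $h$ is non-increasing in $S$, and bounded by $CL$.

\begin{lem}\label{lem:lip}
For every non-empty $S$, we have $h(S)\le h(S^+)+C\Lambda^{D+1}$.
\end{lem}

\begin{proof}
Let $t=10s+4$. Let $\Delta'$ be the process started from $S^+$ at time $t-s$, with the same sets $P_g$. The set $\Delta'_t$ is contained in $\Gamma_t$ and lies within distance $s+1$ of $S$. By Lemma \ref{lem:couple}, $\Delta'_t\subset\Delta_t^S$ except with probability $ne^{-5\Lambda}$. Hence
\[
h(S)\le t+\E h(\Delta_t^S)\le t+\E h(\Delta'_t)+CLne^{-5\Lambda}\le t+\E h\big(\Delta_s^{S^+}\big)+C .
\]
Now consider the process started from $S^+$. By the Markov property,
\[
\E\big[h(\Delta_s^{S^+});\tau_z>s\big]\le h(S^+).
\]
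On $\{\tau_z\le s\}$, \eqref{eq:speed} gives $\rho(z,\Delta_s^{S^+})\le a_0+s$. On this event $h(\Delta_s^{S^+})\le C(s+1)$, by Lemma \ref{lem:tag}(3). Adding the two contributions proves the lemma.
\end{proof}

\begin{prop}\label{prop:conc}
If $R\ge1$ and $\rho(z,S)\le R$, then
\[
\P\big(|\tau_z-h_z(S)|>C\Lambda^{D+2}\sqrt R\big)\le2e^{-4\Lambda}.
\]
\end{prop}

\begin{proof}
The process $M_t=\min(t,\tau_z)+h(\Delta^S_{\min(t,\tau_z)})$ is a martingale. It starts from $h(S)$ and equals $\tau_z$ for $t\ge\tau_z$. By \eqref{eq:speed}, monotonicity and Lemma \ref{lem:lip}, its increments are bounded in absolute value by $C\Lambda^{D+1}$.

By Lemma \ref{lem:tag}(3), there is $t_*\le C(R+\Lambda)\le CR\Lambda$ such that $\P(\tau_z>t_*)\le e^{-4\Lambda}$. The Azuma--Hoeffding inequality gives $|M_{t_*}-M_0|\le C\Lambda^{D+1}\sqrt{t_*\Lambda}$, except with probability $e^{-4\Lambda}$.
\end{proof}

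\subsection{The front on a line}

When $D=1$ the front is a random walk, and we can be more precise.

\begin{lem}\label{lem:line}
Let $D=1$ and $d=\rho(z,S)$, and let $a,t\ge1$ be integers. Then
\begin{align}
\P\big(\rho(z,\Delta_t^S)>a\big)&\le\exp\Big(-\frac{(3t/7+a-d)^2}{2t}\Big)+8^{-a}\qquad\text{if }d\le3t/7+a,\label{eq:l1}\\
\P\big(\rho(z,\Delta_t^S)<d-3t/7-2a\big)&\le4\exp\Big(-\frac{a^2}{2t}\Big).\label{eq:l2}
\end{align}
\end{lem}

\begin{proof}
Let $\sigma_t=\eta_1+\dots+\eta_t$, with independent steps of law \eqref{eq:eta}. Note that $\E\eta=3/7$ and $\E8^{-\eta}=1$.

Let $\rho_t$ be the distance between the tag and $z$. We can couple it with the steps so that $\rho_{u+1}\le\rho_u-\eta_{u+1}$ when $\rho_u\ge1$. When $\rho_u=0$, we have $\rho_{u+1}\le1$. Considering the last visit to $0$ before time $t$, we get
\[
\rho_t\le\max\Big(d-\sigma_t,\ 1+\max_{1\le u\le t}(\sigma_u-\sigma_t)\Big).
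\]
The Azuma--Hoeffding inequality handles the first term. The second exceeds $a$ with probability at most $8^{-a}$, because $v\mapsto8^{\sigma_{t-v}-\sigma_t}$ is a martingale of mean one. This proves \eqref{eq:l1}.

For \eqref{eq:l2} we may assume that $d\ge1$. Split $S$ into its parts to the left and to the right of $z$. By additivity we can treat them separately. The rightmost point of the process started from the left part always follows the rightmost rule of Section \ref{sec:tag}. Its cell is thus a walk with steps \eqref{eq:eta}, with the steps out of the box suppressed. At time $t$ it has advanced by at most
\[
\max_{0\le u\le t}(\sigma_t-\sigma_u)\le\frac{3t}7+2\max_{u\le t}\Big|\sigma_u-\frac{3u}7\Big| .
\]
The last maximum exceeds $a$ with probability at most $2e^{-a^2/(2t)}$. The right part is treated in the same way.
\end{proof}

\section{Cutoff for brickwork circuits}\label{sec:cut}

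Assume from now on that $L\ge40\Lambda$. Then Proposition \ref{prop:relax} also applies with $\e/2$ in place of $\e$. By the Markov property, for all $t$ and all $a\ge1$,
\begin{equation}\label{eq:up}
\P_x\big(R(X_t)>a\big)\le\e/2\quad\Longrightarrow\quad t_x(\e)\le t+C\big(a+k\Lambda^4+\Lambda^{D+1}\big).
\end{equation}
For the lower bounds, note that under $\pi$ two given strings agree on $q$ given wires with probability $(2^{n-q}-1)/(2^n-1)\le2^{-q}$. A ball of integer radius $a\le L$ contains at least $a$ wires. So for every pair $i<j$, every $z$ and every such $a$,
\begin{equation}\label{eq:low}
d_x(t)\ge\P_x\big(\rho(z,\Delta(X_t^i,X_t^j))>a\big)-2^{-a}.
\end{equation}

\subsection{Arbitrary initial tuples}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Proof of \eqref{eq:m1}.} The upper bound is Proposition \ref{prop:relax}. Take a pair and a wire $z$ attaining the maximum in $R$. By \eqref{eq:speed}, for $t\le R-2$ this pair agrees on the ball of radius $0$ around $z$, which has at least three wires. Hence $d_x(t)\ge7/8$, and $t_x(\e)\ge R-1$.

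Next, $X_t$ takes at most $(8!)^{2Dnt/3}$ values, while $|\Omega_k|\ge2^{(n-1)k}$. So $d_x(t)\le1/2$ forces $t\ge ck$. These two bounds give the lower bound in \eqref{eq:m1}.

\emph{Proof of \eqref{eq:m2}.} Let $w=C\Lambda^{D+2}\sqrt R$ be the deviation in Proposition \ref{prop:conc}. Put $t=\lceil T(x)+w\rceil+4a_0$, and choose an integer $a\le C\Lambda$ with $12D2^{-a}\le e^{-4\Lambda}$.

Fix a pair and a wire $z$. Except with probability $2e^{-4\Lambda}$, we have $\tau_z\le t-4a_0$. The strong Markov property at $\tau_z$ and Lemma \ref{lem:tag}(1) then show that $\rho(z,\Delta(X_t^i,X_t^j))>a$ has probability at most $3e^{-4\Lambda}$ in total. By a union bound,
\[
\P_x\big(R(X_t)>a+1\big)\le\tfrac32nk^2e^{-4\Lambda}\le\e/2 .
\]
Now \eqref{eq:up} gives the required upper bound on $t_x(\e)$.

For the lower bound, take a pair and a wire $z$ attaining $T(x)$, and let $a=\lceil2\Lambda\rceil$. By Lemma \ref{lem:tag}(3), there is an integer $u\le C\Lambda$ such that $\P(\tau_z\le u)\ge1/2$ from any set within distance $a$ of $z$. So for $0\le t<T(x)-w-u$,
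\[
\P_x\big(\rho(z,\Delta(X^i_t,X^j_t))\le a\big)\le2\,\P(\tau_z\le t+u)\le4e^{-4\Lambda}.
\]
By \eqref{eq:low}, $d_x(t)\ge1-4e^{-4\Lambda}-2^{-a}>1-\e$. Hence $t_x(1-\e)\ge T(x)-w-u$. Since $t_x(1-\e)\le t_x(\e)$, this proves \eqref{eq:m2}.

\emph{Proof of \eqref{eq:m3}.} Let $D=1$. For a large absolute constant $C_1$, set
\[
a=\Big\lceil C_1\sqrt{R\log\frac{nk}{R\e}}+C_1\Lambda\Big\rceil,\qquad t=\Big\lceil\frac{7R}3\Big\rceil\le4R .
\]
Fix a pair. Among the cells in which it initially differs, choose a minimal set $J$ such that every cell is within distance $R$ of $J$. In a minimal cover by intervals each cell is covered at most twice, so $|J|\le2m/R$.

For $j\in J$, call \emph{targets} the cells $j+la$ of the box with $l\in\mathbb Z$ and $|l|a\le R$. Every cell is within distance $a$ of a target. Apply \eqref{eq:l1} to the targets of $j$, for which $d\le|l|a$. The probability that one of them is at distance more than $a$ from the disagreement set at time $t$ is at most
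\[
2\sum_{l\ge1}e^{-l^2a^2/(8R)}+3R\,8^{-a}.
\]
We sum this over at most $k^2m/R$ choices of the pair and of $j$. For $C_1$ large, the total is at most $\e/2$. Thus $\P_x(R(X_t)>2a+1)\le\e/2$, and \eqref{eq:up} gives the upper bound.

Finally, take a pair and a wire $z$ attaining the maximum in $R$, so that $d=R-1$. Let $t'\ge1$ be any integer with $3t'/7\le R-3a-2$. By \eqref{eq:l2} and \eqref{eq:low},
\[
d_x(t')\ge1-4e^{-a^2/(8R)}-2^{-a}>1-\e .
\]
Hence $t_x(1-\e)\ge7R/3-Ca$, a bound which is trivial if there is no such $t'$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
We always have $R(x)\le m$, with equality if two strings differ only at a corner of the box. So the first claim follows from \eqref{eq:m1}.

Every non-empty $S\subset V$ is the disagreement set of the first two strings of some tuple. Therefore
\[
T_L:=\max_xT(x)=\max_{S,z}h_z(S)
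\]
depends neither on $k$ nor on $\e$. By \eqref{eq:speed} and Lemma \ref{lem:tag}(3), $m-1-a_0\le T_L\le CL$. Taking the maximum over $x$ in \eqref{eq:m2} gives the second claim.

If $D=1$, then $7m/3=7n/9$, and $R\log(nk/(R\e))\le Cn\log(k/\e)$ for all $R\le m$. So the third claim follows from \eqref{eq:m3}.

For fixed $\e$ and $k=o(L/\log^4L)$ we have $\Lambda=O(\log L)$. All the error terms are then $o(L)$, and $\tmix(\e)/\tmix(1-\e)\to1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD86} D. Aldous and P. Diaconis. Shuffling cards and stopping times. \emph{Amer. Math. Monthly} 93, 1986.
\bibitem{Bar} A. Barenco et al. Elementary gates for quantum computation. \emph{Phys. Rev. A} 52, 1995.
\bibitem{BCMRT} O. Blondel, N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli. Fredrickson-Andersen one spin facilitated model out of equilibrium. \emph{Markov Process. Related Fields} 19, 2013.
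\bibitem{BDT} O. Blondel, A. Deshayes and C. Toninelli. Front evolution of the Fredrickson-Andersen one spin facilitated model. \emph{Electron. J. Probab.} 24, 2019.
\bibitem{BH08} A. Brodsky and S. Hoory. Simple permutations mix even better. \emph{Random Structures Algorithms} 32, 2008.
\bibitem{CHH} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478.
\bibitem{DHB} A. Dalzell, N. Hunter-Jones and F. Brand\~ao. Random quantum circuits anticoncentrate in log depth. \emph{PRX Quantum} 3, 2022.
\bibitem{DG} R. Durrett and D. Griffeath. Contact processes in several dimensions. \emph{Z. Wahrsch. Verw. Gebiete} 59, 1982.
\bibitem{E22} A. Ertul. Cutoff for the Fredrickson-Andersen one spin facilitated model. \emph{ALEA} 19, 2022. arXiv:2103.00019.
\bibitem{FI} X. Feng and M. Ippoliti. Dynamics of pseudoentanglement. \emph{J. High Energy Phys.}, 2025.
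\bibitem{GLM} S. Ganguly, E. Lubetzky and F. Martinelli. Cutoff for the East process. \emph{Comm. Math. Phys.} 335, 2015.
\bibitem{GHKO} W. Gay, W. He, N. Kocurek and R. O'Donnell. Pseudorandomness properties of random reversible circuits. \emph{CRYPTO}, 2025.
\bibitem{G96} W. T. Gowers. An almost $m$-wise independent random permutation of the cube. \emph{Combin. Probab. Comput.} 5, 1996.
\bibitem{GHP} L. Gretta, W. He and A. Pelecanos. More efficient approximate $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. \emph{SODA}, 2025.
\bibitem{Gr} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97, 1975.
\bibitem{HO} W. He and R. O'Donnell. Pseudorandom permutations from random reversible circuits. Preprint, 2024.
\bibitem{Ho} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 1963.
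\bibitem{HMMR} S. Hoory, A. Magen, S. Myers and C. Rackoff. Simple permutations mix well. \emph{Theoret. Comput. Sci.} 348, 2005.
\bibitem{K93} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{KRPS} C. von Keyserlingk, T. Rakovszky, F. Pollmann and S. Sondhi. Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws. \emph{Phys. Rev. X} 8, 2018.
\bibitem{LS} N. Lin and A. Smith. Cutoff and a limit shape for the North-East model in the open ergodic regime. arXiv:2612.15842.
\bibitem{NVH} A. Nahum, S. Vijay and J. Haah. Operator spreading in random unitary circuits. \emph{Phys. Rev. X} 8, 2018.
\bibitem{PS} N. Pillai and A. Smith. Mixing on $k$ columns of the transvection walk. arXiv:2605.27212.
\end{thebibliography}

\end{document}
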